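\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand*{\Fq}{\mathbb{F}_q}
\newcommand*{\Kbar}{\overline{K}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\rank}{rank}

\makeatletter
\def\paragraph{\vskip0.5ex\@startsection{paragraph}{4}%
  \z@\z@{-\fontdimen2\font}{\normalfont\bfseries}}
\makeatother

\title{Algebraic graphs have bicliques larger than their dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
K\H{o}v\'ari, S\'os and Tur\'an showed that a $K_{s,s}$-free graph has $O(n^{2-1/s})$ edges, and their bound is conjectured to be tight. The standard extremal constructions come from hypersurfaces over finite fields. We prove that, for large $s$ and in large characteristic, a $K_{s,s}$-free graph of this kind has only $O(n^{2-(1+c)/s})$ edges, where $c>0$ is an absolute constant.
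\end{abstract}
\maketitle

\section{Introduction}
\paragraph{The Tur\'an problem for balanced bicliques.}
Write $\ex(n,H)$ for the maximum size of an $H$-free graph on $n$ vertices. K\H{o}v\'ari, S\'os and Tur\'an \cite{kst} showed that $\ex(n,K_{s,t})=O(n^{2-1/s})$. The central conjecture in the subject says that this is tight already for $t=s$:
\begin{equation}\label{eq:conj}
  \ex(n,K_{s,s})=\Theta(n^{2-1/s}).
\end{equation}
This is known for $s=2$ and $s=3$ \cite{ers,brown}. For large $s$ the best exponent in a lower bound is $2-2/(s+1)$, and it comes from random graphs.

The exponent $2-1/s$ has been attained when $t$ is much larger than $s$. Norm graphs \cite{krs,ars} attain it for $t>(s-1)!$. Building on the random algebraic method of \cite{bbk,bukh_random}, Bukh \cite{bukh} lowered the threshold to $t>9^{s+o(s)}$. All these constructions start with two varieties over a finite field, and join the pairs of points that lie on a hypersurface. It is natural to hope that a better hypersurface would prove \eqref{eq:conj}, or would at least give the exponent $2-(1+o(1))/s$. We show that in large characteristic no hypersurface does either.

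A \emph{hypersurface graph of complexity $M$} over $\Fq$ is given by geometrically irreducible varieties $X,Y\subseteq\mathbb{A}^M$ and $E\subset X\times Y$ with $\dim E=\dim X+\dim Y-1$, each defined over $\Fq$ by at most $M$ equations and inequations of degree at most $M$. Its parts are $X(\Fq)$ and $Y(\Fq)$, and its edge set is $E(\Fq)$. Its \emph{dimension} is $d=\min(\dim X,\dim Y)$. When $\dim X=\dim Y$ and $q$ is large, the graph has $n=\Theta(q^d)$ vertices and $\Theta(n^{2-1/d})$ edges.

\begin{theorem}\label{thm:main}
There are absolute constants $c>0$ and $d_0$ such that for every $M$ there is $\varepsilon>0$ with the following property. Let $G$ be an $n$-vertex hypersurface graph of complexity $M$ and dimension $d$ over a finite field of characteristic greater than $1/\varepsilon$.
\begin{enumerate}
\item[a)] If $d\geq d_0$, then $G$ contains $K_{t,t}$ with $t=\lceil(1+c)d\rceil$. This stays true after any $\varepsilon$-fraction of the edges is deleted.
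\item[b)] If $G$ is $K_{s,s}$-free and $s\geq 2d_0$, then $G$ has $O_M(n^{2-(1+c)/s})$ edges.
\end{enumerate}
\end{theorem}

The proof gives $c=10^{-20}$, which we have not tried to optimize. The factor $1+c$ cannot be raised to $2$, because Milojevi\'c, Sudakov and Tomon \cite{mst} used random polynomials to construct $K_{2d,2d}$-free algebraic graphs of dimension $d$. Some lower bound on $d$ is needed as well. Brown's graph has $d=3$ and no $K_{3,3}$, and Ball and Pepe \cite{ball_pepe} showed that the norm graph with $d=4$ has no $K_{5,5}$.

Theorem~\ref{thm:main} does not decide \eqref{eq:conj}, and it gives no new bound on $\ex(n,K_{s,s})$ itself. It also says nothing about edge varieties of higher codimension, or about small characteristic. The last restriction may matter: Menezes \cite{menezes} recently solved the three-dimensional Erd\H{o}s box problem by a construction in characteristic two.

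\paragraph{Grids in analytic hypersurfaces.}
An \emph{$s$-by-$t$ grid} is a set $S\times T$ with $|S|=s$ and $|T|=t$. The closest earlier work is by Blagojevi\'c, Bukh and Karasev \cite{bbk}. They found grids in real hypersurfaces by topological means, and concluded that the constructions for $s=2,3$ have no real analogue for $s\geq4$. Bukh and Jiang \cite{bukh_jiang} studied the structure of grid-free hypersurfaces, and Chen, Xu and Ye \cite{cxy} proved a barrier for the multilinear method in the box problem.

Over a finite field the difficulty is that the grids must be rational. A hypersurface can have many grids over $\overline{\Fq}$ and none over $\Fq$, as happens for Brown's graph. We deduce Theorem~\ref{thm:main} from a local statement that needs no algebraic closure and no topology.

\begin{theorem}\label{thm:local}
There are absolute constants $c>0$ and $d_0$ such that the following holds. Let $K$ be a field of characteristic zero that is complete for a non-trivial absolute value. Let $d\geq d_0$, and let $f(x,y)$ be analytic near the origin of $K^d\times K^d$. Suppose that at the origin $f=0$, $d_xf\neq0$ and $d_yf\neq 0$. Then every neighborhood of the origin contains a $t$-by-$t$ grid of zeros of $f$ with $t\geq(1+c)d$.
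\end{theorem}

\paragraph{The main idea, briefly.}
One expects any $d$ points to have a common neighbor, so a grid with a short side can be built one vertex at a time. Once both sides exceed $d$, every vertex is overdetermined. We therefore look for a grid whose vertices form infinitesimal clusters, which turns the problem into linear algebra on tangent spaces. This linear algebra could be degenerate. However, we arrange that the degeneracies we must exclude would persist on an open set, where they integrate to an \emph{infinite} grid.

\paragraph{The argument in more detail.}
Start with a grid $\{x_1,\dotsc,x_{d-k}\}\times\{y_1,\dotsc,y_N\}$, where $N$ is a constant and $k$ is a small multiple of $d$. Each $y_i$ can move in a $k$-dimensional space $T_i$ of directions. Each new point $y_i+\eta v$ with $v\in T_i$ imposes one linear condition on the directions $u$ in which we may add new points $x_\ell+\eta u$. Since $u$ has only $d$ coordinates, these conditions have to be dependent.

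Suppose that $D$ dimensions remain available for $u$. Then we can create a dependency from about $D/k$ new vectors $v$. Dependencies get cheaper as $D$ falls, and their total number is of order $k\log(d/k)$. This more than repays the $k$ vertices given up at the start.

For the infinitesimal grid to deform into a true one, the spaces $T_i$ must stay in general position modulo the vectors already chosen. We can prove this at $x_\ell$ only if the earlier dependencies were not made for $x_\ell$. This leads to a dichotomy. If dependencies made for $x_1$ tend to be dependencies for $x_2$ too, we make them all for $x_1$ and put the cluster at $x_2$. Otherwise, we make a few for each of many points $x_\ell$, and put a small cluster at each.

The source of general position is the classical argument that produces the Levi foliation in complex analysis, see \cite{freeman}. The count of dependencies is similar in spirit to the lower bounds for subspace-evasive sets of Ben-Aroya and Shinkar \cite{bs}.

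\paragraph{Organization.}
Section~\ref{sec:tools} has the tools. Section~\ref{sec:config} defines infinitesimal configurations and shows when they yield grids. Section~\ref{sec:plans} proves the general position statement, and Section~\ref{sec:rank} treats the first half of the dichotomy. Theorem~\ref{thm:local} is proved in Section~\ref{sec:grid}, and Theorem~\ref{thm:main} in Section~\ref{sec:finite}.

\section{Analytic and algebraic tools}\label{sec:tools}
\paragraph{Conventions.}
Until the end of Section~\ref{sec:grid}, let $K$ and $f$ be as in Theorem~\ref{thm:local}. We work in an arbitrarily small neighborhood $X\times Y$ of the origin on which $d_xf$ and $d_yf$ do not vanish. Manifolds are $K$-analytic. In characteristic zero they obey the implicit function theorem, the constant rank theorem and the Frobenius theorem \cite[\S\S5, 9]{bourbaki}. A property is \emph{generic} if it holds on a dense open set. For example, the rank of a matrix of analytic functions is generically locally constant.

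Since $d$ is large, there is a multiple $k$ of $2\cdot10^{11}\cdot100!$ with
\[
  10^8k\leq d<(10^8+1)k.
\]
Put
\[
  a=d-k,\qquad m=10^{-11}k,\qquad N=10^{21}.
\]
We may assume that $N\leq k/1000$. As $m/2\geq10^{-20}d$, it is enough to contradict the following standing assumption:
\begin{equation}\label{eq:nogrid}
  \text{the zero set of $f$ in $X\times Y$ has no $(d+m/2)$-by-$(d+m/2)$ grid.}
\end{equation}
In particular, the zero set contains no product of two manifolds of positive dimension.

\paragraph{The Levi form.}
Throughout, $u$ denotes a direction in $X$ and $v$ a direction in $Y$.

\begin{lemma}\label{lem:levi}
Let $X'\subseteq X$ and $Y'\subseteq Y$ be submanifolds with $\dim X'\geq1$ and $\dim Y'\geq2$. Let $E'$ be the manifold of zeros of $f$ in $X'\times Y'$ at which $d_yf$ is non-zero on $TY'$. At a generic point of $E'$,
\begin{enumerate}
\item[a)] $d_xf$ is non-zero on $TX'$, and
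\item[b)] the bilinear form $\partial_u\partial_vf$ on $(TX'\cap\ker d_xf)\times(TY'\cap\ker d_yf)$ has trivial left kernel or trivial right kernel.
\end{enumerate}
The same holds with the roles of $x$ and $y$ exchanged.
\end{lemma}
\begin{proof}
In suitable local coordinates $(w_1,w_2,\dotsc)$ on $Y'$, the manifold $E'$ is a graph $w_1=h(x,w_2,\dotsc)$. If (a) fails on an open set, then $h$ is locally independent of $x$. So $E'$ is locally a product, contrary to \eqref{eq:nogrid}.

Suppose that (b) is not generic. Then on some open set (a) holds, and the left and right kernels $L_x$ and $L_y$ have constant positive dimensions. Let $\alpha$ be the restriction of the $1$-form $d_xf$ to $E'$. Its kernel is $(TX'\cap\ker d_xf)\oplus(TY'\cap\ker d_yf)$, and
\[
  d\alpha\bigl((u,v),(u',v')\bigr)=\partial_{u'}\partial_vf-\partial_u\partial_{v'}f.
\]
Hence the sections of $L_x\oplus L_y$ are exactly the sections $\xi$ of $\ker\alpha$ with $[\xi,\ker\alpha]\subseteq\ker\alpha$. By the Jacobi identity they are closed under brackets. The Frobenius theorem then gives a submanifold $S\subseteq E'$ with tangent spaces $L_x\oplus L_y$. The projections of $S$ to $X$ and $Y$ have constant ranks $\dim L_x$ and $\dim L_y$. Locally, therefore, $S$ lies in a product of two manifolds of these dimensions. It has the same dimension as the product, so it is open in it. This contradicts \eqref{eq:nogrid}.
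\end{proof}

\paragraph{Linear independence.}
When a linear map has coefficients in the algebraic closure $\Kbar$, we extend scalars without further mention.

\begin{lemma}\label{lem:indep}
Let $\pi_1,\dotsc,\pi_p\colon C\to W$ be linear maps. Suppose that $\sum\mu_i\pi_i$ has rank at least $pm$ for every non-zero $\mu\in\Kbar^p$. Then for generic $z_1,\dotsc,z_m\in C$ the $pm$ vectors $\pi_i(z_j)$ are linearly independent.
\end{lemma}
\begin{proof}
Choose the $z_j$ in turn. Modulo the at most $p(m-1)$ vectors obtained so far, each $\sum\mu_i\pi_i$ has a kernel of codimension at least $p$. As $\mu$ ranges over $\mathbb{P}^{p-1}$, these kernels lie in a proper subvariety of $C$. Any $z_j$ outside it will do.
\end{proof}

\section{Definition and uses of configurations}\label{sec:config}
\begin{definition}
A \emph{$j$-by-$h$ base} is a tuple $(x_1,\dotsc,x_j;y_1,\dotsc,y_h)$ with $f(x_\ell,y_i)=0$ for all $\ell,i$, such that the covectors $d_xf(x_\ell,y_i)$ are linearly independent for each fixed $\ell$, and the covectors $d_yf(x_\ell,y_i)$ are linearly independent for each fixed $i$. A \emph{base} means an $a$-by-$N$ base.
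\end{definition}
The equations $f(x_\ell,y_i)=0$ have independent differentials at a base, so the bases of a given size form a manifold.

\begin{lemma}
Bases exist.
\end{lemma}
\begin{proof}
The origin is a $1$-by-$1$ base. Given a $j$-by-$1$ base with $j<a$, let $Y'$ be the manifold of common zeros of $f(x_1,\cdot),\dotsc,f(x_j,\cdot)$ near $y_1$. Lemma~\ref{lem:levi}(a), with the roles exchanged, gives a zero $(x,y)\in X\times Y'$ near $(x_1,y_1)$ at which $d_yf$ is non-zero on $TY'$. Then $(x_1,\dotsc,x_j,x;y)$ is a $(j+1)$-by-$1$ base.

Now suppose that $a$-by-$h$ bases exist, where $h<N$. Consider the pairs consisting of such a base and a point $y$ for which $(x_1,\dotsc,x_a;y)$ is an $a$-by-$1$ base. There are such pairs, since we may take $y=y_1$. Freeze everything except $x_\ell$ and $y$, and apply Lemma~\ref{lem:levi}(a). It shows that generically $d_xf(x_\ell,y)$ is outside the span of the $d_xf(x_\ell,y_i)$. A pair with this property for every $\ell$ is an $a$-by-$(h+1)$ base.
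\end{proof}

We call the elements $\ell\in[a]$ \emph{centers}, and the elements $i\in[N]$ \emph{sites}. Let $V$ be the dual of $K^d$. For a given base, define
\[
  T_i=\bigcap_{\ell\in[a]}\ker d_yf(x_\ell,y_i),\qquad \nu_{\ell i}=d_xf(x_\ell,y_i)\in V.
\]
Note that $\dim T_i=k$. Let $\beta_{\ell i}\colon T_i\to V$ send $v$ to the covector $u\mapsto\partial_u\partial_vf(x_\ell,y_i)$.

\begin{definition}
A \emph{configuration} is a base together with a finite list of vectors in each $T_i$, called the \emph{arrows at $i$}. For $A\subseteq[N]$, let $R_\ell(A)\subseteq V$ be spanned by $\nu_{\ell i}$ and $\beta_{\ell i}(v)$, over all $i\in A$ and all arrows $v$ at $i$. Put $W_\ell=V/R_\ell([N])$. A set of arrows is \emph{$\ell$-independent} if their images $\beta_{\ell i}(v)$ together with $\nu_{\ell1},\dotsc,\nu_{\ell N}$ are linearly independent.
\end{definition}

A map from $\bigoplus_i T_i$, or from a subspace of it, to a quotient of $V$ indexed by $\ell$ will mean the map induced by $\sum_i\beta_{\ell i}$ unless we say otherwise.

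\begin{proposition}\label{prop:lift}
Consider a configuration in which the arrows at each site $i$ are a basis of a subspace $\Delta_i\subseteq T_i$. Let $\Lambda$ be a set of centers, and let $[N]=I_1\cup\dotsb\cup I_p$ be a partition. Let $R_{\ell\sigma}$ be spanned by $R_\ell(I_1\cup\dotsb\cup I_{\sigma-1})$ and $\nu_{\ell1},\dotsc,\nu_{\ell N}$, and put
\[
  C_{\ell\sigma}=\ker\Bigl(\bigoplus_{i\in I_\sigma}\Delta_i\to V/R_{\ell\sigma}\Bigr).
\]
Suppose that for each $\sigma$ at most one $\ell\in\Lambda$ has $C_{\ell\sigma}\neq0$, and that for this $\ell$
\begin{enumerate}
\item[a)] the projection $C_{\ell\sigma}\to\Delta_i$ is injective for every $i\in I_\sigma$, and
\item[b)] the map $\bigoplus_{i\in I_\sigma}T_i\to V/R_{\ell\sigma}$ is surjective.
\end{enumerate}
Then the zero set of $f$ in $X\times Y$ contains a grid with sides
\[
  a+\sum_{\ell\in\Lambda}\dim W_\ell\qquad\text{and}\qquad N+\sum_i\dim\Delta_i.
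\]
\end{proposition}
\begin{proof}
For $\ell\in\Lambda$, let $B_\ell$ be a basis of the annihilator $U_\ell\subseteq K^d$ of $R_\ell([N])$. The grid will consist of the points $x_\ell$ and $x_\ell+\eta u$ on one side, and of the points $y_i$ and $y_i+\eta v$ on the other. There is an unknown vector $u$ near each element of $B_\ell$, and an unknown vector $v$ near each arrow at $i$. For $\eta\neq0$, these points form a grid of zeros if all the functions
\begin{gather*}
  \eta^{-1}f(x_\ell+\eta u,y_i),\qquad \eta^{-1}f(x_\ell,y_i+\eta v),\\
  \eta^{-2}\bigl(f(x_\ell+\eta u,y_i+\eta v)-f(x_\ell+\eta u,y_i)-f(x_\ell,y_i+\eta v)\bigr)
\end{gather*}
vanish. They extend analytically to $\eta=0$, where they equal
\begin{equation}\label{eq:limit}
  \partial_uf(x_\ell,y_i),\qquad\partial_vf(x_\ell,y_i),\qquad\partial_u\partial_vf(x_\ell,y_i).
\end{equation}
The bases $B_\ell$ and the arrows are a common zero of \eqref{eq:limit}. We claim that the differentials of \eqref{eq:limit} in the unknowns $u,v$ are independent there. The implicit function theorem then gives a solution for each small $\eta\neq0$, and the resulting points are distinct.

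Take a linear dependence among the differentials, and let $\omega(u,v)$ be the coefficient of $\partial_u\partial_vf$. By the definition of a base, it suffices to show that $\omega=0$. Varying one $u\in B_\ell$ gives
\begin{equation}\label{eq:varyu}
  \sum_i\sum_{v\text{ at }i}\omega(u,v)\beta_{\ell i}(v)\in\operatorname{span}(\nu_{\ell1},\dotsc,\nu_{\ell N}).
\end{equation}
Varying one arrow $v$ at $i$ in a direction $w\in T_i$ gives
\begin{equation}\label{eq:varyv}
  \sum_{\ell\in\Lambda}\sum_{u\in B_\ell}\omega(u,v)\,\beta_{\ell i}(w)(u)=0.
\end{equation}
Suppose that $\omega\neq0$, and let $I_\sigma$ be the last block that has an arrow $v$ with $\omega(\cdot,v)\neq0$. Put $z_u=\sum_v\omega(u,v)v\in\bigoplus_{i\in I_\sigma}\Delta_i$, summing over the arrows in this block. By \eqref{eq:varyu}, $z_u\in C_{\ell\sigma}$ for $u\in B_\ell$. So only one center $\ell$ contributes to the block.

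Write $\sum_{u\in B_\ell}u\otimes z_u=\sum_ju_j\otimes z^j$, where the $z^j$ are a basis of $C_{\ell\sigma}$ and $u_j\in U_\ell$. For $i\in I_\sigma$ and $w\in T_i$, equation \eqref{eq:varyv} says that $\sum_j\beta_{\ell i}(w)(u_j)\,z^j_i=0$. The components $z_i^j$ are independent by (a). Hence each $u_j$ annihilates $\beta_{\ell i}(T_i)$ for all $i\in I_\sigma$. It also annihilates $R_{\ell\sigma}$, so $u_j=0$ by (b). This contradicts the choice of $\sigma$.
\end{proof}

\section{Construction of generic configurations}\label{sec:plans}
A \emph{plan} is a finite sequence of steps that attach arrows to a base. Each step has a set $I$ of sites not used by the earlier steps, and a number $h$. It picks $h$ elements of $\bigoplus_{i\in I}T_i$, and makes their components into arrows. In a \emph{free step} the elements are arbitrary. In a \emph{relation step} $(I,h,\ell,A)$ they are taken from the \emph{relation space}
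\[
  \ker\Bigl(\bigoplus_{i\in I}T_i\to V/R_\ell(A)\Bigr).
\]
Here $A$ consists of $I$ and some previously used sites, and $R_\ell(A)$ is computed before the step. A center is \emph{idle} if it is the $\ell$ of no relation step.

The ways to carry out a plan $P$ form a manifold $Z(P)$, built as follows. Start with the manifold of bases. At each step, take as new unknowns the new arrows and, for a relation step, the coefficients that express their images through the generators of $R_\ell(A)$. These unknowns satisfy a homogeneous linear system, which includes the equations defining the $T_i$. Its matrix is analytic in the earlier variables. Restrict to the dense open set on which the rank is locally constant, and pass to the total space of the bundle of solutions.

We need two properties of this construction.
\begin{enumerate}
\item[(Z1)] The tangent space of $Z(P)$ is the whole solution space of the linearized equations. This holds for bases. At each step the dimension of the manifold grows by the nullity of the system, and that of the linearized solution space grows by no more.
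\item[(Z2)] Forgetting the last step is an open map with dense image. Forgetting an unused point $y_i$ is an open map to the corresponding manifold with one site fewer. Generic properties pull back under both maps.
\end{enumerate}

The next lemma is our only source of general position. It allows the arrows to satisfy any number of relations at the other centers.

\begin{lemma}\label{lem:general}
Let $\lambda$ be an idle center of a plan $P$. Let $I$ be a set of unused sites, and let $A\supseteq I$ contain all the used sites. Then, generically on $Z(P)$, the map $\bigoplus_{i\in I}T_i\to V/R_\lambda(A)$ is injective or surjective.
\end{lemma}
\begin{proof}
It suffices to treat $I=\{j\}$. Indeed, we may then go through the sites of $I$ in turn, after each one appending a free step that puts $k$ arrows there. By (Z2) we may also discard the sites outside $A$. The conclusion is an open condition wherever $\dim R_\lambda(A)$ is locally constant, so we need only prove that it is dense.

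Let $Z^-$ be the manifold for $P$ without the site $j$. Consider the map on $Z^-$ that forgets the coordinates of $x_\lambda$. Near a generic point it has constant rank. So its fibers are submanifolds $X'\subseteq X$, and their tangent spaces are the kernels of its differential. Since $\lambda$ is idle, the only equations that involve $x_\lambda$ are $f(x_\lambda,y_i)=0$, and $\partial_vf(x_\lambda,y_i)=0$ for the arrows $v$ at $i$. By (Z1), the tangent space of $X'$ at each of its points is the annihilator of $R_\lambda(A\setminus\{j\})$.

If $\dim X'=0$, then $V/R_\lambda(A)=0$ and we are done. Otherwise, let $Y'$ be the manifold of common zeros near $y_j$ of the functions $f(x_\ell,\cdot)$ with $\ell\neq\lambda$. It has dimension $k+1$. Moving $(x_\lambda,y_j)$ slightly among the zeros of $f$ in $X'\times Y'$ keeps us in $Z(P)$. At such a zero, $TY'\cap\ker d_yf=T_j$, and $TX'\cap\ker d_xf$ is the dual of $V/R_\lambda(A)$. Lemma~\ref{lem:levi}(b) completes the proof.
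\end{proof}

\section{Lower bound on the rank of \texorpdfstring{$\Psi_\mu$}{Psi}}\label{sec:rank}
In this section we show that a relation at one center is far from being a relation at another, even after its components are rescaled.

Fix a plan $P$ with idle centers $\ell$ and $\lambda$, possibly equal. Fix a set $I$ of $2J$ unused sites, where $J\geq10^4$. Let $D$ be $d-N$ minus the number of arrows in $P$, and assume that
\begin{equation}\label{eq:DJ}
  |D-Jk|\leq0.6k.
\end{equation}
Call a point of $Z(P)$ \emph{regular} if its arrows are both $\ell$-independent and $\lambda$-independent. In that case $\dim W_\ell=\dim W_\lambda=D$. For $\mu\in\Kbar^I$, define
\[
  \Psi_\mu\colon\ker\Bigl(\bigoplus_{i\in I}T_i\to W_\ell\Bigr)\longrightarrow W_\lambda,\qquad (v_i)\mapsto\sum_{i\in I}\mu_i\beta_{\lambda i}(v_i).
\]
We begin with an easy case, and then use it to handle all $\mu$.

\begin{lemma}\label{lem:easy}
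At a generic regular point, $\rank\Psi_\mu\geq0.4k$ for every $\mu$ that has both a zero entry and a non-zero entry.
\end{lemma}
\begin{proof}
Write $D=Jk+e$ and $e^-=\max(-e,0)$. By Lemma~\ref{lem:general}, the direct sum of any $J$ of the spaces $T_i$ maps to each of $W_\ell$ and $W_\lambda$ with a kernel of dimension $e^-$.

Choose $J+1$ sites that include $i_0$ and $i_1$ with $\mu_{i_0}=0\neq\mu_{i_1}$. The part of the domain of $\Psi_\mu$ supported on these sites has dimension at least $k-e$. On this part, the kernel of $(v_i)\mapsto(\mu_iv_i)$ is supported away from $i_1$, so it has dimension at most $e^-$. The image is supported away from $i_0$, so it loses at most $e^-$ dimensions when mapped to $W_\lambda$. Thus $\rank\Psi_\mu\geq k-e-2e^-=k-|e|$.
\end{proof}

\begin{lemma}\label{lem:hard}
Suppose that $\ell\neq\lambda$. At a generic regular point, $\rank\Psi_\mu>k/100$ for every $\mu\neq0$.
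\end{lemma}
\begin{proof}
Put $\rho=k/100$. The conclusion is an open condition wherever the domain of $\Psi_\mu$ has locally constant dimension. So, if the lemma fails, there is a non-empty open set of regular points at each of which $\rank\Psi_\mu\leq\rho$ for some $\mu\neq0$. By Lemma~\ref{lem:easy}, we may assume that $\mu$ has no zero entry. Working generically over this open set, we shall extend $P$ and obtain a large grid from the single center $\lambda$, which will remain idle.

In this proof $W_\ell$ and $W_\lambda$ refer to the plan $P$. For a family $\Delta$ of subspaces $\Delta_i\subseteq T_i$, $i\in I$, let $z_\ell(\Delta)$ be the nullity of $\bigoplus\Delta_i\to W_\ell$, and define $z_\lambda(\Delta)$ likewise. Rescaling by $\mu$ preserves $\bigoplus\Delta_i$, so
\begin{equation}\label{eq:share}
  z_\lambda(\Delta)\geq z_\ell(\Delta)-\rho.
\end{equation}

First use free steps to attach $D-100.5k$ arrows to at most $J-1$ sites of $I$, with at most $k$ at each. By Lemma~\ref{lem:general}, their images in $W_\lambda$ are independent. Then, for $j=100,99,\dotsc,3$ in turn, append a relation step $(I_j,k/j,\ell,A_j)$. Here $I_j$ consists of $j+1$ new sites of $I$, and $A_j$ is the set of all sites used up to and including this step. There are enough sites, since $\sum_j(j+1)=5145<J$.

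At any moment, let $\Delta$ be the family of spans of the new arrows. Let $\tau$ be the number of new arrows, and let $g$ be the sum of $k/j$ over the steps $j$ performed so far. Just before step $j$ we have $D-\tau+g=(j+\frac12)k$. We show by induction that the arrows at each site are linearly independent, and that
\begin{equation}\label{eq:induct}
  z_\lambda(\Delta)\leq g\leq z_\ell(\Delta).
\end{equation}

Assume this just before step $j$. Let $W_\ell'$ and $W_\lambda'$ be the quotients of $W_\ell$ and $W_\lambda$ by the images of $\Delta$. By \eqref{eq:share} and \eqref{eq:induct}, both have dimension within $\rho$ of $(j+\frac12)k$. Lemma~\ref{lem:general} now gives
\begin{equation}\label{eq:mds}
\begin{gathered}
  \text{the $j+1$ spaces $T_i$, $i\in I_j$, span $W'_\lambda$, and}\\
  \text{the direct sum of any $j$ of them injects into $W'_\lambda$.}
\end{gathered}
\end{equation}
Fix $i\in I_j$, and enlarge $\Delta$ by the full spaces $T_{i'}$ for $i'\in I_j\setminus\{i\}$. This leaves $z_\lambda$ unchanged. Hence, by \eqref{eq:share} and \eqref{eq:induct}, it increases $z_\ell$ by at most $\rho$. It follows that the projection from the relation space of step $j$ to $T_i$ has nullity at most $\rho$. The relation space has dimension at least
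\[
  (j+1)k-\dim W_\ell'-N\geq k/2-\rho-N.
\]
So the projection has rank at least $k/2-2\rho-N>k/3$, and the $k/j$ generic arrows at $i$ are linearly independent.

Step $j$ therefore increases $z_\ell$ by at least $k/j$. By \eqref{eq:mds}, the kernel of $\bigoplus_{i\in I_j}\Delta_i\to W_\lambda'$ injects into each $\Delta_i$. So the step increases $z_\lambda$ by at most $k/j$, which completes the induction.

Apply Proposition~\ref{prop:lift} with $\Lambda=\{\lambda\}$. The first block consists of all sites outside $I_{100}\cup\dotsb\cup I_3$, and its arrows are $\lambda$-independent. The remaining blocks are $I_{100},\dotsc,I_3$, and for them \eqref{eq:mds} gives (a) and (b). At the end we have $D-\tau+g=2.5k$ and $g=k\sum_{j=3}^{100}1/j>3.5k$. So one side of the grid is at least $a+2.5k-\rho>d+k$, and the other is
\[
  d-D+\tau=d+g-2.5k>d+k.
\]
This contradicts \eqref{eq:nogrid}.
\end{proof}

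\section{Construction of the grid}\label{sec:grid}
We now make $m$ relations at each of the centers $1,\dotsc,r$, where $r=4k/m=4\cdot10^{11}$. Put $D_1=d$. For $\sigma=1,\dotsc,r$, let $J_\sigma$ be an integer nearest to $D_\sigma/k$, and put $D_{\sigma+1}=D_\sigma-2J_\sigma m$. While $D_\sigma\geq10k$ we have $D_{\sigma+1}\geq(1-2.1m/k)D_\sigma$. Hence
\begin{equation}\label{eq:sizes}
  D_{r+1}\geq e^{-8.5}d>2\cdot10^4k,\qquad J_\sigma\geq10^4,\qquad 2J_\sigma m<k/400.
\end{equation}
Choose disjoint sets of sites $I_1,\dotsc,I_r$ with $|I_\sigma|=2J_\sigma$. They have fewer than $10^{20}$ elements in all. Put $A_\sigma=I_1\cup\dotsb\cup I_\sigma$. We want to carry out the relation steps $(I_\sigma,m,\sigma,A_\sigma)$ without creating any unintended relation at any of these centers.

Consider a configuration with arrows on $A_\sigma$. For $\lambda>\sigma$, call it \emph{$\lambda$-good} if its arrows are $\lambda$-independent. For $\lambda\leq\sigma$, call it \emph{$\lambda$-good} if, for every $i\in I_\lambda$, the arrows at the sites other than $i$ are $\lambda$-independent.

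The center $\ell$ is no longer idle after step $\ell$, so Section~\ref{sec:rank} does not apply to it directly. We first treat each $\ell$ separately. Let $P_\ell$ be the plan above, except that $A_\sigma$ is replaced by $A_\sigma\setminus I_\ell$ in the steps $\sigma>\ell$. In $P_\ell$ no later step depends on step $\ell$.

\begin{lemma}\label{lem:one}
After $\sigma$ steps of $P_\ell$, a generic configuration is $\lambda$-good for $\lambda=\ell$ and for all $\sigma<\lambda\leq r$.
\end{lemma}
\begin{proof}
We use induction on $\sigma$, the case $\sigma=0$ being trivial. Let $P$ consist of the steps before $\sigma$ other than step $\ell$. If $\ell<\sigma$, then step $\ell$ can be postponed until after $P$, which changes the manifold only by a nowhere dense set. So, by (Z2), we may use the generic properties of $P$.

Both $\sigma$ and $\lambda$ are idle in $P$. The arrows of $P$ are $\sigma$-independent and $\lambda$-independent by induction. The number $D$ for $P$ differs from $D_\sigma$ by at most $N+k/400$. So Section~\ref{sec:rank} applies to $P$, the centers $\sigma$ and $\lambda$, and the set $I_\sigma$.

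Let $C$ be the relation space of step $\sigma$. It has codimension at most $N$ in the domain of $\Psi_\mu$. Let $W$ be the space $W_\lambda$ just before step $\sigma$ of $P_\ell$. It is the quotient of the target of $\Psi_\mu$ by at most $k/400$ vectors, which come from step $\ell$. For $i\in I_\sigma$, let $\pi_i\colon C\to W$ send $(v_j)_j$ to $\beta_{\lambda i}(v_i)$. Then
\[
  \rank\sum_i\mu_i\pi_i\geq\rank\Psi_\mu-N-k/400.
\]

Suppose that $\lambda\neq\sigma$. By Lemma~\ref{lem:hard} and \eqref{eq:sizes}, the right side exceeds $k/400>|I_\sigma|m$ for every $\mu\neq0$. By Lemma~\ref{lem:indep}, the new arrows have independent images in $W$, as required.

The remaining case is $\lambda=\sigma=\ell$. Fix $i\in I_\ell$. The same argument applies to the maps $\pi_j$ with $j\neq i$, with Lemma~\ref{lem:easy} in place of Lemma~\ref{lem:hard}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
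Fix a base. Let $\mathcal{T}$ be the set of ways to carry out the steps $(I_\sigma,m,\sigma,A_\sigma)$ on it so that, just before each step $\sigma$,
\begin{equation}\label{eq:tower}
\begin{gathered}
  \text{the arrows are $\sigma$-independent, and}\\
  \textstyle\bigoplus_{i\in I_\sigma}T_i\to V/R_\sigma(A_\sigma)\text{ is surjective.}
\end{gathered}
\end{equation}
These conditions are Zariski-open, and they fix the dimension of the relation space. So $\mathcal{T}$ is obtained from a point by repeatedly passing to a Zariski-open subset and to a vector bundle over it. If it is non-empty, it is an irreducible variety with Zariski-dense $K$-points.

For each $\ell\leq r$, a generic configuration of $P_\ell$ lies in the set $\mathcal{T}$ for its own base. Indeed, a relation modulo $R_\sigma(A_\sigma\setminus I_\ell)$ is also a relation modulo $R_\sigma(A_\sigma)$. The first condition in \eqref{eq:tower} follows from Lemma~\ref{lem:one}. The second follows from Lemma~\ref{lem:general}, since $2J_\sigma k\geq D_\sigma$. This configuration is $\ell$-good by Lemma~\ref{lem:one}.

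By (Z2), we can therefore choose one base for which $\mathcal{T}$ has an $\ell$-good point for each $\ell\leq r$. Being $\ell$-good is Zariski-open. So some $K$-point of $\mathcal{T}$ is $\ell$-good for all $\ell\leq r$ at once. Take this configuration.

The arrows at each site are linearly independent, because each site lies outside some $I_\ell$. For $\ell\leq r$, consider the kernel of
\[
  \bigoplus_i\Delta_i\to V/\operatorname{span}(\nu_{\ell1},\dotsc,\nu_{\ell N}).
\]
By $\ell$-goodness, it injects into $\Delta_i$ for each $i\in I_\ell$, so it has dimension at most $m$. Step $\ell$ supplies $m$ independent elements of it, all supported on $A_\ell$. So they span it. In the notation of Proposition~\ref{prop:lift}, we conclude that $C_{\ell\sigma}=0$ for $\sigma\neq\ell$, and that $C_{\ell\ell}$ satisfies (a). Condition (b) follows from \eqref{eq:tower}. Moreover, all the spaces $W_1,\dotsc,W_r$ have dimension $D_{r+1}-N+m$, which exceeds $m/2$.

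It remains to use up these dimensions. By Lemma~\ref{lem:general} for the empty plan, we may assume that the base was chosen so that any $10^8+1$ of the spaces $T_i$ span $V/\operatorname{span}(\nu_{\ell1},\dotsc,\nu_{\ell N})$, for each $\ell$. So, while $W_\ell\neq0$, at most $10^8$ of the spaces $T_i$ map to zero in $W_\ell$. There are more than $10^8r$ sites outside $A_r$. Since $K$ is infinite, one of them has a vector whose image is non-zero in each of $W_1,\dotsc,W_r$. Add such vectors as arrows, one at a time, until $\dim W_\ell=m/2$ for every $\ell\leq r$. This creates no new relations.

Apply Proposition~\ref{prop:lift} with $\Lambda=[r]$ and the blocks $I_1,\dotsc,I_r,[N]\setminus A_r$. One side of the grid is $a+rm/2=d+k$. The other side is
\[
  N+\sum_i\dim\Delta_i=\dim R_1([N])+m=d+m/2.
\]
This contradicts \eqref{eq:nogrid}.
\end{proof}

\section{Application to the Tur\'an problem}\label{sec:finite}
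We use the theorem of Lang and Weil \cite{lang_weil}: a geometrically irreducible variety of dimension $e$ and bounded complexity over $\Fq$ has $(1+o(1))q^e$ rational points. It implies that over an infinite ultraproduct of finite fields, every geometrically irreducible variety has a Zariski-dense set of rational points \cite{ax}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Suppose that (a) fails for some $M$. Then there are hypersurface graphs $G_j$ of complexity $M$, over fields of characteristic tending to infinity, in which an $o(1)$-fraction of the edges meets every $K_{t,t}$. We may assume that they all have the same dimension $d\geq d_0$.

Let $F$ be a non-principal ultraproduct of the fields. It has characteristic zero. Dimension and geometric irreducibility are first-order properties of varieties of bounded complexity. So we obtain geometrically irreducible varieties $X$, $Y$ and $E$ over $F$, with $E$ of codimension one in $X\times Y$. Let $\Gamma\subset X^t\times Y^t$ be the variety of ordered $t$-by-$t$ grids in $E$.

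We claim that, for every proper closed $F$-subvariety $E_0\subset E$, some grid in $\Gamma(F)$ avoids $E_0$.

Suppose first that $E$ fails to dominate one factor, say $X$. Then $E$ is dense in $X_0\times Y$, where $X_0$ is geometrically irreducible of positive dimension. The grids that avoid $E_0$ form a dense open subset of $X_0^t\times Y^t$, and so one of them is rational.

Suppose now that $E$ dominates both factors. By generic smoothness, there is an $F$-point of $E\setminus E_0$ at which $X$, $Y$ and $E$ are smooth and both projections of $E$ are submersions. A local equation $f$ of $E$ has $d_xf\neq0$ and $d_yf\neq0$ there. Let $K$ be the field of Laurent series over $F$. Near our point, $X(K)$ and $Y(K)$ are analytic manifolds. Restrict $f$ to a product of $d$-dimensional submanifolds on which both differentials remain non-zero. Theorem~\ref{thm:local} gives a grid $z\in\Gamma(K)$ that avoids $E_0$. The field $F$ has characteristic zero and is algebraically closed in $K$. Hence the $F$-Zariski closure of $z$ in $\Gamma$ is geometrically irreducible, and one of its $F$-points avoids $E_0$. This proves the claim.

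The Zariski closure of $\Gamma(F)$ in $\Gamma$ has finitely many irreducible components. Each is geometrically irreducible, because its rational points are dense. For some component $Z$, all the $t^2$ maps $Z\to E$ that pick out an edge of the grid are dominant. Otherwise, the closures of the non-dominant images would form a set $E_0$ that violates the claim. After replacing $Z$ by an open subset, every fiber of these maps has dimension at most $\dim Z-\dim E$.

Now return to the graphs $G_j$. For infinitely many $j$ we get $(1+o(1))q^{\dim Z}$ ordered copies of $K_{t,t}$, where $q$ is the size of the field. Each edge lies in $O(q^{\dim Z-\dim E})$ of them. So $o(q^{\dim E})$ edges cannot meet them all, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
By (a), either $d<d_0$ or $(1+c)d<s$. In both cases $d\leq s/(1+c)$. Let $d'=\max(\dim X,\dim Y)$. If $\varepsilon$ is small enough, then $n=\Theta(q^{d'})$ and $G$ has $O_M(q^{d+d'-1})$ edges. For $d\leq1$ this is $O_M(n)$. For $d\geq2$ it is $O_M(n^{1+(d-1)/d'})$, and
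\[
  1+\frac{d-1}{d'}\leq2-\frac1d\leq2-\frac{1+c}{s}.\qedhere
\]
\end{proof}

\end{document}
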